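\documentclass{amsart}
\title[The Cayley numbers]{A determination of the Cayley numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prob}[thrm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}
\def\PSL{{\rm PSL}}\def\PGL{{\rm PGL}}\def\SL{{\rm SL}}\def\GL{{\rm GL}}
\def\AGL{{\rm AGL}}\def\PSU{{\rm PSU}}\def\Sz{{\rm Sz}}\def\M{{\rm M}}
\def\F{\mathbb{F}}\def\Z{\mathbb{Z}}

\usepackage{hyperref}

\begin{document}

\begin{abstract}
When all vertex-transitive graphs on $n$ vertices are Cayley graphs, $n$ is said to be a Cayley number. Maru\v si\v c asked in 1983 which integers have this property, and the question has long been reduced to square-free $n$. We answer it: a square-free integer is a Cayley number if and only if it has no divisor in one of five families. Four of these are given by simple divisibility conditions, and the fifth is the list, due to Li and Seress, of the square-free orders of vertex-primitive non-Cayley graphs. We also show that the number of Cayley numbers up to $x$ is asymptotic to $2e^{-\gamma}x/\log\log\log x$, which solves a problem of Dobson and Spiga.
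\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Groups, graphs and digraphs are finite throughout. A permutation group is {\bf regular} if it is transitive and its point stabilisers are trivial. By~\cite{Sabidussi}, a (di)graph is a Cayley (di)graph precisely when its automorphism group has a regular subgroup. The {\bf $2$-closure} $G^{(2)}$ of $G\le\Sym(\Omega)$ consists of the permutations that agree on each pair of points with some element of $G$, and $G$ is {\bf $2$-closed} if $G=G^{(2)}$. Automorphism groups of (di)graphs are $2$-closed.

We say that $n$ is a {\bf Cayley number} when there is no vertex-transitive non-Cayley graph on $n$ vertices. Taking disjoint unions shows that the divisors of a Cayley number are Cayley numbers. The problem of finding all Cayley numbers goes back to Maru\v si\v c~\cite{Marusic1983}. By work of Maru\v si\v c~\cite{Marusic1985} and of McKay and Praeger~\cite{McKayP1994,McKayP1996}, those that are not square-free are $12$ and the squares and cubes of primes.

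Among square-free integers, the answer is known for products of two primes~\cite{McKayP1996} and of three primes~\cite{MillerP,GambleP,Seress,HassaniIP,IranmaneshP}. Li and Seress~\cite{LiS2005} determined explicitly the set
$$\mathcal P:=\{m\text{ square-free}\mid\text{some vertex-primitive graph of order $m$ is not Cayley}\}.$$
Dobson~\cite{Dobson2000,Dobson2008} showed that a graph of order $n$ with a solvable transitive group of automorphisms is Cayley when $\gcd(n,\phi(n))=1$, and also, for square-free $n$, when $\gcd(n,\phi(n))$ is a prime $q$ and no prime divisor of $n$ is $1$ modulo $q^2$. The first Cayley numbers with arbitrarily many prime factors were found by Dobson and Spiga~\cite{DobsonS}. They constructed a very sparse infinite set of primes such that all square-free products of its elements are Cayley numbers.

In this paper we settle the square-free case, and with it Maru\v si\v c's problem.

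\begin{thrm}\label{main}
For a square-free positive integer $n$, the following are equivalent:
\begin{enumerate}
\item $n$ is a Cayley number;
\item every transitive $2$-closed group of degree $n$ has a regular subgroup (so every vertex-transitive digraph of order $n$ is a Cayley digraph);
\item $n$ has no divisor of any of the following types:
\begin{description}
\item[(A)] $pq$, with $p,q$ primes and $q^2\mid p-1$;
\item[(B)] $pqr$, with $p,q,r$ primes, $p\mid q-1$ and $q\mid r-1$;
\item[(C)] $r(q+1)$, with $q$ a prime power and $r$ an odd prime dividing $q-1$;
\item[(D)] $rp(p-1)/2$, with $p\equiv3\pmod 4$ a prime and $r$ an odd prime dividing $p+1$;
\item[(E)] an element of $\mathcal P$.
\end{description}
\end{enumerate}
\end{thrm}

We call $n$ {\bf admissible} if it is square-free and satisfies~(3). Our second result solves~\cite[Problem~4.1]{DobsonS}, which asks how fast the counting function of the Cayley numbers grows. (Here $\gamma$ is Euler's constant and $\log_k$ is the $k$-fold iterated logarithm.)

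\begin{thrm}\label{count}
The number of Cayley numbers not exceeding $x$ is
$$\left(2e^{-\gamma}+O\left(\frac{\log_4x}{\log_3x}\right)\right)\frac{x}{\log_3x}.$$
\end{thrm}

The implication (3)$\Rightarrow$(2) in Theorem~\ref{main} comes from two results on permutation groups. The first extends the square-free results of Dobson quoted above. Its proof, unlike that of the second, does not use the classification of the finite simple groups.

\begin{thrm}\label{solvable}
Let $n$ be square-free with no divisor of type {\bf (A)} or {\bf (B)}. If $G$ is a solvable transitive group of degree $n$, then $G^{(2)}$ has a regular subgroup.
\end{thrm}

\begin{thrm}\label{reduction}
Every transitive $2$-closed group of admissible degree has a solvable transitive subgroup.
\end{thrm}

As a further consequence, the set of primes in~\cite{DobsonS} can be made to contain the prime divisors of any given odd square-free Cayley number; see Corollary~\ref{cor}.

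\subsection{Structure of the paper}
Section~\ref{sec:basics} has three parts: we count the admissible integers, we describe the subgroups of admissible index in simple groups, and we construct the non-Cayley graphs that we need. The four theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:comments} contains some remarks and an open problem.

\section{Basics}\label{sec:basics}

\subsection{Number theory}

Let $\mathcal Z$ be the set of odd integers greater than $1$ that lie in $\mathcal P$ or have the form $2^t+1$ or $p(p-1)/2$. Every odd integer of type {\bf (C)}, {\bf (D)} or {\bf (E)} has a divisor in $\mathcal Z$.

Cameron, Neumann and Teague~\cite{CNT} proved that the number of $m\le u$ which are the degree of a primitive group not containing $\Alt(m)$ is $2\pi(u)+O(u^{1/2})$. The degrees $p$ and $p+1$, with $p\ge5$ prime, account for $2\pi(u)+O(1)$ of these, and the odd elements of $\mathcal P$ are among the others. Hence
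\begin{equation}\label{eq:Z}
|\{e\in\mathcal Z\mid e\le u\}|\ll u^{1/2}.
\end{equation}

The next proof follows the method used by Erd\H os~\cite{Erdos} to count the $n$ with $\gcd(n,\phi(n))=1$. We need two standard estimates, in which $p$ denotes a prime. First, by Brun's sieve~\cite[Chapter~2]{HR}, uniformly over all sets $S$ of primes,
\begin{equation}\label{eq:brun}
|\{n\le x\mid\text{no element of $S$ divides }n\}|\ll x\exp\Big(-\sum_{p\in S,\ p\le x}1/p\Big).
\end{equation}
Second, by~\cite{Pomerance}, uniformly for $k\ge2$ and $x\ge3$,
\begin{equation}\label{eq:pom}
\sum_{p\le x,\ p\equiv1\ (\mathrm{mod}\ k)}\frac1p=\frac{\log_2x+O(\log k)}{\phi(k)}.
\end{equation}

\begin{lemma}\label{ntlemma}
The number of admissible $n\le x$ is $(2e^{-\gamma}+O(\log_4x/\log_3x))\,x/\log_3x$.
\end{lemma}

\begin{proof}
Put $L:=\log_2x$, $y:=L^{1/2}/\log L$ and $z:=L^{1/2}\log L$. For $w\in\{y,z\}$, the number of $n\le x$ with no prime divisor at most $w$ is $x\prod_{p\le w}(1-1/p)+O(2^w)$. Since $\log w=\frac12\log L+O(\log\log L)$, Mertens' theorem shows that this has the form in the statement. So it suffices to prove that each of the following two sets has $O(x/(\log L)^2)$ elements.

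The first set consists of the admissible $n\le x$ having a prime divisor $q\le y$. Such an $n$ has no prime divisor congruent to $1$ modulo $q^2$. By Eqs.~\eqref{eq:brun} and~\eqref{eq:pom}, the set has size $\ll yx\exp(-L/y^2)=yx\exp(-(\log L)^2)$, which is small enough.

The second set consists of the non-admissible $n\le x$ all of whose prime divisors exceed $z$. Each such $n$ has a divisor $d$ which is the square of a prime, or is of type {\bf (A)} or {\bf (B)}, or lies in $\mathcal Z$. The size of the set is at most $x\sum1/d$, where $d\le x$ runs over such integers with all prime divisors larger than $z$. Squares contribute $O(1/z)$ to the sum, and $\mathcal Z$ contributes $O(z^{-1/2})$ by Eq.~\eqref{eq:Z}. By Eq.~\eqref{eq:pom}, types {\bf (A)} and {\bf (B)} contribute
$$\ll\sum_{q>z}\frac{L+\log q}{q^3}+\sum_{p>z}\frac1p\sum_{q\equiv1\ (\mathrm{mod}\ p)}\frac{L+\log q}{q^2}\ll\frac L{z^2}=\frac1{(\log L)^2}.\qedhere$$
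\end{proof}

\subsection{Group theory}

We use freely the Schreier conjecture, Dickson's list of the subgroups of $\PSL(2,q)$~\cite[II.8.27]{Huppert}, and the information on small simple groups in~\cite{Atlas}. Recall that, in a group of square-free order, the Sylow subgroup for the largest prime is normal. We also need two classification theorems.

\begin{thrm}[{see~\cite{Cameron}}]\label{2trans}
A non-solvable $2$-transitive group of square-free degree $m$ has a $2$-transitive simple socle $T$. Up to automorphisms of $T$, the action is one of the following: $\Alt(m)$ acting naturally; $\PSL(d,q)$ on the $(q^d-1)/(q-1)$ projective points; $\PSU(3,s)$ on $s^3+1$ points, $s\ge3$; $\Sz(s)$ on $s^2+1$ points; $\PSL(2,11)$ or $\M_{11}$ on $11$ points; $\Alt(7)$ on $15$ points; $\M_{22}$ on $22$ points; $\M_{23}$ on $23$ points.
\end{thrm}

The second is a consequence of the classification by Li and Seress~\cite{LiS2005} of the primitive groups with a regular subgroup of square-free order. It can also be read off from~\cite{LiPX} or~\cite[Theorem~1.1]{LiXia}.

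\begin{thrm}\label{LS}
Let $G$ be a primitive group of composite square-free degree $m$ with a regular subgroup. Then $G$ is almost simple, and either $G$ is $2$-transitive or $T=\soc(G)$ appears in Table~$\ref{table}$.
\end{thrm}

\begin{table}[ht]
\begin{tabular}{lll}
\hline
$T$&$m$&point stabiliser in $T$\\
\hline
$\Alt(p)$&$p(p-1)/2$&$\Sym(p-2)$\\
$\PSL(2,p)$&$p(p-1)/2$&dihedral of order $p+1$; also $\Alt(4)$, $\Sym(4)$, $\Alt(5)$\\
&&for $p=11$, $23$, $59$, respectively\\
$\M_{11}$&$55$&$3^2{:}\mathrm{SD}_{16}$\\
$\M_{23}$&$253$&$\PSL(3,4){:}2$ or $2^4{:}\Alt(7)$\\
$\PSL(2,29)$&$203$&$\Alt(5)$\\
$\PSL(5,2)$&$155$&$2^6{:}(\Sym(3)\times\PSL(3,2))$\\
\hline
\end{tabular}
\smallskip
\caption{In the first two rows, $p\ge7$ is a prime with $p\equiv3\pmod4$.}\label{table}
\end{table}

In every row, if $p$ is the largest prime divisor of $m$, then $m/p$ is an odd divisor of $p-1$ greater than $1$, and the normaliser in $T$ of a Sylow $p$-subgroup is solvable and transitive.

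\begin{lemma}\label{primitive}
Let $G$ be an almost simple primitive group with socle $T$ and square-free degree $m\notin\mathcal P$. Then $T$ is $2$-transitive or appears in Table~$\ref{table}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{2trans} we may assume that $G$ is not $2$-transitive, so $m$ is composite by Burnside's theorem. As $|G|$ is even, $G$ is intransitive on unordered pairs and preserves a graph that is neither complete nor empty. The automorphism group $A$ of this graph is primitive and not $2$-transitive, and it has a regular subgroup because $m\notin\mathcal P$. So $\soc(A)$ is in Table~\ref{table}, and $T\le\soc(A)$.

Suppose that $T<\soc(A)$. The largest prime divisor $p$ of $m$ divides $|T|$. Outside the first row, the only possibility is $\PSL(2,11)<\M_{11}$, and then $T$ is in the table. In the first row, $T$ is a $2$-transitive group of degree $p$ and $G$ is primitive on pairs. We cannot have $T=\PSL(2,2^t)$, as $p\equiv3\pmod4$. Nor can we have $T=\PSL(d,q)$ with $d\ge3$, since the pairs on a projective line would form a block. Thus $T$ is $\PSL(2,11)$, $\M_{11}$ or $\M_{23}$, and is in the table.
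\end{proof}

\begin{lemma}\label{forbidden}
Let $n$ be square-free with no divisor in $\mathcal P$. Then none of the following divides $n$:
\begin{description}
\item[(i)] $\binom c2$ with $c\ge5$, unless $c$ is a prime with $c\equiv3\pmod4$; $\binom c3$ with $c\ge7$;
\item[(ii)] $10$, $15$, $35$, $66$, $77$, $91$, $759$;
\item[(iii)] $(q^d-1)(q^{d-1}-1)/(q-1)^2$, with $q$ a prime power, $d\ge3$ and $(d,q)\ne(3,2)$.
\end{description}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{primitive} to $\Alt(c)$ on $2$-subsets or $3$-subsets, to $\M_{22}$ on $77$ points, to $\M_{24}$ on $759$ points, and to $\Aut(\PSL(d,q))$ on incident point--hyperplane pairs.
\end{proof}

\begin{lemma}\label{coprime}
Let $n$ be admissible and let $H_1,H_2$ be proper subgroups of a non-abelian simple group $T$. Then $|T:H_1||T:H_2|$ does not divide $n$.
\end{lemma}

\begin{proof}
Otherwise $T$ has two maximal subgroups whose indices are coprime divisors of $n$. By Lemma~\ref{primitive}, both indices are listed in Theorem~\ref{2trans} or Table~\ref{table}. For a fixed $T$, any two square-free indices in these lists have a common factor, unless their product is a multiple of $10$ or $15$. (This happens for $\Alt(5)$, $\Alt(7)$ and $\PSL(2,29)$. Note that $p+1$ is not square-free when $p\equiv3\pmod4$.) Lemma~\ref{forbidden} gives a contradiction.
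\end{proof}

\begin{lemma}\label{types}
Let $n$ be admissible, let $T$ be a non-abelian simple group and let $H<T$ with $|T:H|$ dividing $n$. Then, up to automorphisms of $T$, one of the following holds.
\begin{description}
\item[(I)] $T=HS$, where $S$ is solvable and is the normaliser of a Sylow subgroup.
\item[(II)] $H\le M<T$, where $T$ is $2$-transitive on the cosets of $M$, and
\begin{enumerate}
\item[(a)] $H=M$; or
\item[(b)] $T=\M_{11}$, $M=\M_{10}$ and $H=\Alt(6)$; or
\item[(c)] $T=\PSL(3,q)$ with $3\nmid q-1$, $M$ is the stabiliser of a point, $H$ is transitive on the $q+1$ lines through this point, and $H$ contains the kernel of the action of $M$ on these lines.
\end{enumerate}
Moreover, either the $\Aut(T)$-conjugates of $M$ form one $T$-class, or they form two $T$-classes and $2|T:H|\nmid n$.
\item[(III)] $T=\PSL(d,q)$ with $d\ge3$, and for some $D\le\F_q^*$ the action on the cosets of $H$ is that of $\SL(d,q)$ on the $D$-orbits of non-zero vectors of $\F_q^d$.
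\end{description}
\end{lemma}

\begin{proof}
Let $M$ be a maximal subgroup containing $H$, and put $m:=|T:M|$ and $k:=|M:H|$. Thus $m$ and $k$ are coprime and square-free. If $N\unlhd M$, then $|N:H\cap N|$ divides $k$. So, when $N$ is non-abelian simple and $N\nleq H$, the integer $k$ is divisible by the index of a maximal subgroup of $N$, and Lemma~\ref{primitive} applies to this index. We use this remark and Lemma~\ref{forbidden} repeatedly.

\smallskip\noindent{\sc Case 1:} the action on the cosets of $M$ is in Table~\ref{table}. We show that $n$ is odd and $H=M$, so that {\bf (I)} holds.

Let $p$ be the largest prime divisor of $m$ and let $\ell$ be a prime dividing $m/p$. Then $2\ell p$ is of type {\bf (B)}, so $n$ is odd. Suppose that $k>1$, and let $r$ be a prime dividing $k$.

For $T=\PSL(2,p)$ in the second row, $r$ divides $|M|=p+1$ and $rm$ is of type {\bf (D)}. For $\M_{11}$ we have $r=3$, and for $\PSL(5,2)$ we have $r\in\{3,7\}$; so $15$ or $35$ divides $n$. For $\PSL(2,29)$ we have $k\in\{5,15\}$, so $35\mid n$. For $\M_{23}$, the group $M$ has no subgroup of index $5$, so we may take $r\in\{3,7\}$, and then $759$ or $77$ divides $n$. Finally, let $T=\Alt(p)$. A maximal subgroup of $\Alt(p-2)$ whose index is an odd divisor of $n$ has index $p-2$ or $(p-2)(p-3)/2$. Hence $p-2\mid k$ and $\binom p3\mid n$. Each alternative is a contradiction.

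\smallskip
In the remaining cases $T$ is $2$-transitive on the cosets of $M$, and $m\ne15$. Suppose that $k=1$. Then {\bf (I)} holds for $\PSL(2,11)$ of degree $11$, {\bf (III)} holds for $\PSL(d,q)$ with $d\ge3$, and {\bf (II)}(a) holds otherwise. In the last event, the class of $M$ is $\Aut(T)$-invariant except for $\Alt(6)$ of degree $6$, where there are two classes and $12\nmid n$. From now on, let $k>1$.

\smallskip\noindent{\sc Case 2:} $T=\Alt(m)$. If $m=5$, then $3\mid k$ and $15\mid n$, which is impossible. If $m\ge6$, the remark above applied to $\Alt(m-1)$ gives $m-1\mid k$. So $m(m-1)\mid n$, and $m$ is a prime with $m\equiv3\pmod4$ by Lemma~\ref{forbidden}. But then $m(m-1)$ has a divisor of type {\bf (B)}.

\smallskip\noindent{\sc Case 3:} $T$ is a Mathieu group, or $T=\PSL(2,11)$ and $m=11$. For $\M_{22}$ we get $21\mid k$, so $77\mid n$. For $\M_{23}$ we get $22\mid k$, and $2\cdot11\cdot23$ is of type {\bf (B)}. When $m=11$, none of $6$, $10$, $15$ divides $k$. For $\M_{11}$ this forces $H=\Alt(6)$, which is {\bf (II)}(b). For $\PSL(2,11)$ it forces $k=5$, and {\bf (I)} holds with $S=11{:}5$.

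\smallskip\noindent{\sc Case 4:} $m=q+1$ and $T$ is $\PSL(2,q)$, $\PSU(3,s)$ with $q=s^3$, or $\Sz(s)$ with $q=s^2$. Let $p$ be the characteristic. A prime dividing $|M|$ but not $m$ is either $p$ or an odd divisor of $q-1$. As $n$ has no divisor of type {\bf (C)}, we get $k=p$.

Write $M=U{:}C$ with $|U|=q$. We may assume that $C\le H$, so $C$ normalises the subgroup $H\cap U$ of index $p$ in $U$. Since $C$ is irreducible on $U/\Phi(U)$, this quotient has order $p$. Hence $T=\PSL(2,p)$ and $\binom{p+1}2\mid n$, a contradiction.

\smallskip\noindent{\sc Case 5:} $T=\PSL(d,q)$ with $d\ge3$, and $M$ is the stabiliser of a point. Let $(d,q)=(3,2)$. Then $k\neq6$, as $42$ is of type {\bf (B)}. If $k=3$, then {\bf (I)} holds with $S=7{:}3$. If $k=2$, then {\bf (II)}(c) holds, and $28\nmid n$.

Now let $(d,q)\ne(3,2)$. By Lemma~\ref{forbidden}, $m':=(q^{d-1}-1)/(q-1)$ does not divide $k$. Pass to preimages in $\SL(d,q)$, so that $M=O{:}\GL(d-1,q)$ with $O\cong\F_q^{d-1}$. If $O\nleq H$, then $H\cap O$ has prime index in $O$ and so contains exactly one $\F_q$-hyperplane of $O$. This hyperplane is normalised by $H$, which gives $m'\mid k$. Therefore $O\le H$. Put $\bar H:=H/O\le\GL(d-1,q)$, and let $Z$ be the centre of $\GL(d-1,q)$. If $\bar H\ge\SL(d-1,q)$, then {\bf (III)} holds, so assume otherwise.

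If $(d,q)=(3,3)$, then $n$ is odd because $26$ is of type {\bf (A)}. So $k=3$, $\bar H$ is a Sylow $2$-subgroup of $\GL(2,3)$, and {\bf (II)}(c) holds.

In all other cases $\PSL(d-1,q)$ is simple and $\SL(d-1,q)$ is perfect. So $H_0:=(\bar HZ/Z)\cap\PSL(d-1,q)$ is a proper subgroup of $\PSL(d-1,q)$, and its index $k_0$ divides $k$. A maximal subgroup containing $H_0$ has index different from $m'$. By Lemma~\ref{primitive}, either $(d,q)=(6,2)$, or $d=3$ and $q\in\{4,5,9,29\}$, or $d=3$ and $q\ge7$ is a prime with $q\equiv3\pmod4$. Most of these are excluded at once:
\begin{itemize}
\item $(d,q)=(6,2)$ gives $m=63$, and $q=4$ gives $m=21$ and $6\mid k$; in both cases $9\mid n$;
\item $q=7$ gives $m=57$, which is of type {\bf (A)}, and $q=9$ gives $m=91$;
\item $q=11$ gives $7\mid m$ and $11\mid k$, so $77\mid n$;
\item $q=29$ gives $13\mid m$ and $7\mid k$, so $91\mid n$.
\end{itemize}

If $q=5$, then $5\mid k$, so $n$ is odd and $k=5$. Thus $Z\le\bar H$ and $\bar H/Z\cong\Sym(4)$ is transitive on the projective line. This is {\bf (II)}(c).

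Finally, let $q\ge19$ be a prime with $q\equiv3\pmod4$. By Case~1 applied to $H_0$, the integer $n$ is odd, $|H_0|=q+1$ and $k_0=q(q-1)/2$. The group $H_0$ has order coprime to that of a Borel subgroup of $\PSL(2,q)$, so it is transitive on the projective line. Now $k/k_0$ divides $2(q-1)$ and is odd and coprime to $k_0$. Hence $k=k_0$ and $Z\le\bar H$. Also $3\nmid q-1$, since otherwise $3$ divides both $m$ and $k$. So {\bf (II)}(c) holds.
\end{proof}

\begin{lemma}\label{normaliser}
The normaliser in the symmetric group of a solvable transitive group $R$ of square-free degree is solvable.
\end{lemma}

\begin{proof}
If $R\ne1$, choose a prime $p$ with $O_p(R)\ne1$. The orbits of $O_p(R)$ have size $p$ and are permuted by the normaliser. The kernel of this action embeds in a direct power of $\AGL(1,p)$, and the image is solvable by induction.
\end{proof}

\subsection{Graphs}

Integers of type {\bf (A)} are not Cayley numbers~\cite{AlspachP,McKayP1994}, and neither are those of type {\bf (E)}, by definition. For type {\bf (B)}, and for types {\bf (C)} and {\bf (D)} with at most three prime factors, see~\cite{MillerP,MarusicS,Seress,HassaniIP,IranmaneshP}. We give proofs that cover all cases.

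\begin{lemma}\label{typeB}
An integer $pqr$ of type {\bf (B)} is not a Cayley number.
\end{lemma}

\begin{proof}
Choose $a\in\Z_q^*$ of order $p$ and $\omega\in\Z_r^*$ of order $q$. Let $\Gamma$ have vertex set $\Z_p\times\Z_q\times\Z_r$ and three kinds of edges, joining $(i,t,x)$ respectively to
$$(i,t,x\pm\omega^{a^{-i}t}),\qquad(i,t\pm a^i,x),\qquad(i\pm1,t,y)\ \text{ for all }y\in\Z_r.$$
The maps sending $(i,t,x)$ to $(i,t,x+1)$, to $(i,t+1,\omega^{a^{-i}}x)$ and to $(i+1,at,x)$ generate a transitive group of automorphisms.

An edge of the first kind lies in $r$ triangles if $p=2$, and in $2r$ otherwise. An edge of the second kind lies in at most one. An edge of the third kind lies in $r+4$ triangles if $p=3$, and in $4$ otherwise. As $r\ge7$, automorphisms preserve the three kinds. Hence they preserve the partitions given by $i$, by $t$ and by $(i,x)$, whose parts are the components of the subgraphs formed by suitable kinds of edges.

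Suppose that $R\le\Aut(\Gamma)$ is regular, and take $\rho,\sigma\in R$ of orders $r$ and $q$. As $p<q<r$, the element $\rho$ fixes the coordinates $i$ and $t$, and $\sigma$ fixes $i$. Considering the cycles formed by the edges of the first two kinds, we find
$$(i,t,x)^\rho=(i,t,x+c_i),\qquad(i,t,x)^\sigma=(i,t+c,\pm\omega^{a^{-i}c}x+b_i),$$
where $c_i\ne0$ and $c\neq0$. The signs are all $+$ because $\sigma$ has odd order. Since $\sigma$ normalises $\langle\rho\rangle$, the multiplier $\omega^{a^{-i}c}$ does not depend on $i$. This contradicts $a\ne1$.
\end{proof}

The graphs in the next proof are well-known antipodal covers of complete graphs~\cite[Section~12.5]{BCN}.

\begin{lemma}\label{typeC}
A square-free integer $r(q+1)$ of type {\bf (C)} is not a Cayley number.
\end{lemma}

\begin{proof}
Let $D$ be the subgroup of index $r$ in $\F_q^*$, and note that $-1\in D$. The vertices of $\Gamma$ are the sets $Du$ with $0\ne u\in\F_q^2$, and $Du$ is adjacent to $Dv$ when $\det(u,v)\in D$. The group $\Sigma\mathrm L(2,q)$, generated by $\SL(2,q)$ and the field automorphisms, acts transitively on $\Gamma$.

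Call the $r$ vertices in a $1$-space a fibre. Two distinct vertices have a common neighbour exactly when they lie in different fibres, so $A:=\Aut(\Gamma)$ permutes the fibres. This action is faithful. Indeed, suppose that $g\in A$ fixes every fibre and maps $Du$ to $D\lambda u$, and choose $v$ with $\det(u,v)=1$. Then $Du,Dv,D(u+v)$ form a triangle, and $g$ multiplies the last two vertices by $\lambda^{-1}$. So $\lambda^2\in D$, and $\lambda\in D$.

Thus $A$ is a $2$-transitive group of degree $q+1$ whose socle contains $T:=\PSL(2,q)$. We claim that $\soc(A)=T$. This is clear if $q=4$, so let $q\ge7$ and use Theorem~\ref{2trans}.

If $A\ge\Alt(q+1)$, then a vertex stabiliser has index $r<q$ in a fibre stabiliser, so it contains $\Alt(q)$ and is $2$-transitive on the neighbours of the vertex. But the neighbours $D(x,1)$ and $D(y,1)$ of $D(1,0)$ are adjacent exactly when $x-y\in D$, a contradiction. The unitary and Suzuki groups of degree $q+1$ are smaller than $T$. In $\PSL(d,s)$ with $d\ge3$, a two-point stabiliser has an orbit of size $s-1<(q-1)/2$ on the remaining points, whereas in $T$ all such orbits have size at least $(q-1)/2$. Finally, $q+1\notin\{11,15,22,23\}$. The claim follows.

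So $\mathrm P\Sigma\mathrm L(2,q)\le A\le\mathrm P\Gamma\mathrm L(2,q)$. An element of $A\setminus T$ of odd prime order is therefore induced by a semilinear map whose order equals that of its field automorphism. By Hilbert's Theorem~90 this map fixes a non-zero vector, and hence a vertex. Consequently, if $R\le A$ is regular, then $R\cap T$ contains every element of $R$ of odd prime order. So $|R\cap T|$ is square-free and is divisible both by $r$ and by an odd prime divisor of $q+1$. By Dickson's list, $T$ has no such subgroup.
\end{proof}

\begin{lemma}\label{typeD}
A square-free integer $m=rp(p-1)/2$ of type {\bf (D)} is not a Cayley number.
\end{lemma}

\begin{proof}
Suppose that $m$ is a Cayley number, so that it has no divisor in $\mathcal P$. Lemma~\ref{forbidden} excludes $p=11$ and $p=23$, so $p\ge19$. Let $T:=\PSL(2,p)$ and let $H$ be a dihedral subgroup of order $(p+1)/r$, so $|T:H|=m$. When $p=59$, the group $H$ does not embed in $\Alt(5)$. Hence, by Lemma~\ref{primitive}, every subgroup strictly between $H$ and $T$ is dihedral of order $p+1$.

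Take $g\in T$ of order $p$, and let $\Gamma$ be the graph on the right cosets of $H$ in which $Hx$ is adjacent to $Hy$ when $xy^{-1}\in HgH\cup Hg^{-1}H$. It is connected, since $\langle H,g\rangle=T$, and its valency is at most $2|H|<p$. Let $R$ be a regular subgroup of $A:=\Aut(\Gamma)$. The degree $m$ does not occur in Table~\ref{table}, so $A$ is imprimitive by Theorem~\ref{LS}. Let $\mathcal B$ be a non-trivial system of blocks. The blocks have size $r$, the stabiliser $M>H$ in $T$ of the block containing $H$ is dihedral of order $p+1$, and $T$ is primitive on $\mathcal B$.

Since $|M\cap M^g|\le4$, we have $|MgM|\ge(p+1)^2/4>2|H|^2$. Therefore no two blocks are completely joined. Suppose that the kernel $K$ of $A$ on $\mathcal B$ is non-trivial, and so primitive on each block. The kernel of $K$ on one block acts trivially on each adjacent block, as otherwise it would be transitive there and the two blocks would be completely joined. By connectivity, $K$ is faithful on a block. So $\soc(K)$ is a simple group of order prime to $p$, and it is therefore centralised by $T$. As $\soc(K)$ is transitive on each block, it follows that $H\unlhd M$, which is false. Thus $K=1$.

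The quotient graph on $\mathcal B$ has valency at most $2(p+1)$, so $A$ is primitive but not $2$-transitive on $\mathcal B$. A Hall $r'$-subgroup of $R$ is regular on $\mathcal B$. Since $T$ does not embed in $\Alt(p)$, Theorem~\ref{LS} gives $A\le\PGL(2,p)$. Now $R$ has a normal Sylow $p$-subgroup, so $|R|$ divides $p(p-1)$. This contradicts $r\mid p+1$.
\end{proof}

\section{Proof of Theorems~\ref{main},~\ref{count},~\ref{solvable} and~\ref{reduction}}\label{sec:proofs}

Both parts of the argument compare the kernels of a normal subgroup on different blocks, and use the $2$-closure to act on unrelated blocks independently. This device, like the use of the Frattini argument to descend to a solvable group, is familiar from work on the Cayley isomorphism problem and on groups of square-free degree; see~\cite{Muzychuk,Dobson2008,DMMN}.

\subsection{Solvable groups}

Let $n$ be as in Theorem~\ref{solvable} and let $\pi$ be the set of its prime divisors. Call $q\in\pi$ a {\bf source} if $q\mid p-1$ for some $p\in\pi$. For $p\in\pi$, let $U_p$ be the largest $\pi$-subgroup of $\F_p^*$. We have three basic facts.
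\begin{description}
\item[(S1)] $|U_p|$ is a product of distinct sources, since there is no divisor of type {\bf (A)}.
\item[(S2)] If $p$ is a source then $U_p=1$, since there is no divisor of type {\bf (B)}.
\item[(S3)] If $|R|$ divides $n$ and $R_0\le R$, then every homomorphism $R_0\to U_p$ extends to $R$.
\end{description}
To see {\bf (S3)}, let $q$ be a source dividing $|R|$. By {\bf (S2)} and Burnside's theorem, $R$ has a normal $q$-complement, so every homomorphism $R_0\to\Z_q$ extends to $R$. Now use {\bf (S1)}.

Passing to a quotient does not respect $2$-closure, so the induction has to carry some extra information. A {\bf marked set} $\mathcal X$ is a set $\Omega$ together with a finite family of markings, indexed by a set $J$. The marking $j$ consists of a source $q_j$, a partition $\mathcal C_j$ of $\Omega$ and, for each $C\in\mathcal C_j$, a set $L_j(C)$ on which $\Z_{q_j}$ acts regularly. All these sets are disjoint. We write $L_j:=\bigcup_CL_j(C)$, and $L_j(x):=L_j(C)$ for $x\in C$. An {\bf automorphism} of $\mathcal X$ is a permutation $f$ of $\Omega\cup\bigcup_jL_j$ that preserves $\Omega$ and each $\mathcal C_j$, and maps each $L_j(C)$ to $L_j(C^f)$ commuting with $\Z_{q_j}$.

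For $x,y\in\Omega$, let $J(x,y)$ be the set of $j$ for which $x$ and $y$ lie in the same class of $\mathcal C_j$, and put
$$D(x,y):=\{x,y\}\cup\bigcup_{j\in J(x,y)}L_j(x).$$
The {\bf closure} $\overline G$ of $G\le\Aut(\mathcal X)$ is the group of all automorphisms that agree on each $D(x,y)$ with some element of $G$. When $J=\emptyset$, this is $G^{(2)}$.

\begin{prop}\label{marked}
Let $\mathcal X$ be a marked set with $|\Omega|$ dividing $n$, and let $G\le\Aut(\mathcal X)$ be a solvable $\pi$-group that is transitive on $\Omega$. Then $\overline G$ has a subgroup of order $|\Omega|$ that is transitive on $\Omega$.
\end{prop}

\begin{proof}
We use induction on $|\Omega|$, the case $|\Omega|=1$ being trivial. Let $\mathcal B$ be the set of orbits of a minimal normal subgroup of $G^\Omega$. These blocks have prime size $p$. Let $Q$ be a Sylow $p$-subgroup of the kernel of $G$ on $\mathcal B$; it is transitive on each block. By the Frattini argument, $N_G(Q)$ is transitive on $\mathcal B$, and hence so is a Hall $p'$-subgroup $H$ of $N_G(Q)$. We may replace $G$ by $QH$.

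\smallskip\noindent{\sc Step 1:} coordinates. For $B\in\mathcal B$, let $Q_{(B)}$ be the kernel of $Q$ on $B$, which has index $p$. Let $\mathcal E$ be the partition of $\mathcal B$ in which two blocks are equivalent when they have the same kernel. If $B$ and $B'$ are inequivalent, then $Q$ is transitive on $B\times B'$. For $B\in E\in\mathcal E$, regard $V_E:=Q/Q_{(B)}$ as a $1$-dimensional $\F_p$-space. The group $H$ permutes these spaces by conjugation.

The stabiliser $H_B$ induces a $p'$-subgroup of $\AGL(1,p)$ on $B$, so it fixes a point. Hence we can choose origins $o_B\in B$ forming an $H$-orbit. The points of $B$ can then be written uniquely as $o_B+v$ with $v\in V_E$, and $(o_B+v)^h=o_{B^h}+v^h$ for $h\in H$.

Call $j$ {\bf coarse} if $Q$ fixes every class of $\mathcal C_j$. If $j$ is not coarse, then each $C\in\mathcal C_j$ meets each block in at most one point, since the blocks have prime size. The stabiliser $Q_C$ is then $Q_{(B)}$ for any block $B$ meeting $C$, so $Q$ has $p$ classes in each of its orbits on $\mathcal C_j$. In either case, let $C^Q$ be the union of the $Q$-images of $C$. The sets $C^Q$ define a partition $\mathcal C_j'$ of $\mathcal B$.

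\smallskip\noindent{\sc Step 2:} the quotient. Let $J_p:=\{j\mid q_j=p\}$. In Steps~2 and~3 we ignore the markings in $J_p$.

For $j\notin J_p$, the $p$-group $Q_C$ acts trivially on $L_j(C)$. So $L_j(C)$ is in natural bijection with the set $L_j'(C^Q)$ of $Q$-orbits on $\bigcup_{u\in Q}L_j(C^u)$. We write the elements of $L_j$ as pairs $(C,z)$ with $z\in L_j'(C^Q)$. The pairs $(\mathcal C_j',L_j')$ are markings of $\mathcal B$.

The stabiliser $H_E$ acts on $V_E$ by scalars from $U_p$, so there is an $H$-invariant choice of one $U_p$-orbit $O_E$ of non-zero vectors in each $V_E$. For each prime $q$ dividing $|U_p|$, add a marking of $\mathcal B$ with partition $\mathcal E$, whose set over $E$ is the quotient of $O_E$ by the subgroup of index $q$ in $U_p$. By {\bf (S1)}, $O_E$ is the direct product of these quotients.

We obtain a marked set $\mathcal X'$ on $\mathcal B$, on which $H$ acts; write $D'(B,B')$ for its sets $D(\cdot,\cdot)$. By induction, the closure of $H$ on $\mathcal X'$ has a subgroup $R$ of order $|\mathcal B|$ that is transitive on $\mathcal B$.

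\smallskip\noindent{\sc Step 3:} lifting. Each $f\in R$ preserves $\mathcal E$ and induces $U_p$-equivariant bijections $O_E\to O_{E^f}$. These extend to linear maps $V_E\to V_{E^f}$. Define $(o_B+v)^f:=o_{B^f}+v^f$.

Given $x\in B$ and $y\in B'$, take $h\in H$ agreeing with $f$ on $D'(B,B')$. There is $u\in Q$ such that $hu$ agrees with $f$ on $x$ and $y$: take $u=1$ if $B$ and $B'$ are equivalent, and use transitivity on $B^f\times B'^f$ otherwise. In particular, $f$ preserves each $\mathcal C_j$. Define $(C,z)^f:=(C^f,z^f)$. As $u$ acts trivially on each $L_j'$, the element $hu$ agrees with $f$ on $D(x,y)$. This embeds $R$ in $\overline G$.

For $s=(s_E)\in\prod_EV_E$, let $t_s$ add $s_E$ to the points of each block in $E$. On any two points $t_s$ agrees with an element of $Q$. So, setting $(C,z)^{t_s}:=(C^{t_s},z)$, we have $t_s\in\overline G$. The group $R$ normalises the group of all $t_s$, and acts on it as on the module induced from the $R_E$-module $V_E$. By {\bf (S3)}, the character $R_E\to U_p$ of $V_E$ extends to $R$. By Frobenius reciprocity there is an $R$-invariant line $\langle s\rangle$, and all coordinates of $s$ are non-zero because $R$ is transitive on $\mathcal E$. Then $\langle t_s\rangle R$ has order $|\Omega|$ and is transitive. This completes the proof when $J_p=\emptyset$.

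\smallskip\noindent{\sc Step 4:} the markings in $J_p$. Now let $p$ be a source, so $U_p=1$ by {\bf (S2)}. Each $O_E$ is a single vector. Using these vectors as bases, identify $\Omega$ with $\mathcal B\times\Z_p$. Then $H$ and $R$ act on the first coordinate only, and we may take $t=t_s$ to be $(B,a)\mapsto(B,a+1)$. An element $u\in Q$ acts as $(B,a)\mapsto(B,a+\tau_B(u))$, where $\tau_B\colon Q\to\Z_p$ is a homomorphism and $\tau_{B^h}(u^h)=\tau_B(u)$ for $h\in H$. We claim the following.
\begin{description}
\item[($*$)] Let $x=(B,a)$, $y=(B',a')$, $j\in J(x,y)$, and let $h\in H$ with $B^h=B'$. Then $h$ fixes every class of $\mathcal C_j$ meeting $B$. If $j$ is not coarse, then $a=a'$.
\end{description}
Indeed, if $C$ is the class of $x$, then $h$ stabilises $C^Q$. This suffices when $j$ is coarse. Otherwise, the stabiliser of $C^Q$ induces a $\pi$-subgroup of $\AGL(1,p)$ on the $p$ classes inside $C^Q$. This subgroup has order $p$, so $h$ fixes all these classes. Then $x^h=(B',a)$ and $y$ both lie in $C\cap B'$, and $a=a'$.

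For $j\in J_p$, the $p'$-group $H_C$ acts trivially on $L_j(C)$. So we can identify $L_j$ with $\mathcal C_j\times\Z_p$ in such a way that $H$ acts on the first coordinate only. Let $R$ act in the same way. In Step~3, the element $h$ now agrees with $f$ on all of $B\cup B'$, and hence on the full set $D(x,y)$. Thus $R\le\overline G$.

It remains to extend $t$. Fix $B_0\in\mathcal B$ and $u\in Q$ with $\tau_{B_0}(u)=1$. For $j\in J_p$ and $a\in\Z_p$, define $c_j(a)$ by $(C,z)^u=(C^u,z+c_j(a))$, where $C$ is the class of $(B_0,a)$. Then put
$$(C,z)^t:=(C^t,z+c_j(a))\quad\text{whenever $C\in\mathcal C_j$ contains a point $(B,a)$}.$$
This is well defined: if $j$ is coarse then $c_j$ is constant, and otherwise $C$ determines $a$ by ($*$). Moreover, $t$ commutes with $H$ and $R$.

We show that $t\in\overline G$. Let $x\in B$ and $y\in B'$. Conjugating by $H$, we may assume that $B=B_0$. Then $u$ agrees with $t$ on $D(x,y)$, except possibly at $y$. Choose $h\in H$ with $B^h=B'$, and put $Q_1:=[Q,\langle h\rangle]$. By coprime action, $Q=C_Q(h)Q_1$. The union of the sets $L_j(x')$, for $x'\in B$ and $j\in J(x,y)\cap J_p$, is $Q$-invariant, and $h$ fixes it pointwise by ($*$). Hence $Q_1$ fixes it pointwise.

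If the restrictions of $\tau_B$ and $\tau_{B'}$ to $Q_1$ are linearly independent, choose $w\in Q_1$ with $\tau_B(w)=0$ and $\tau_{B'}(wu)=1$. Then $w$ fixes $x$ and fixes $L_j(x)$ pointwise for every $j\in J(x,y)$. So $wu$ agrees with $t$ on $D(x,y)$.

If the restrictions are dependent, then either both vanish, or $h$ multiplies the restriction of $\tau_B$ by a scalar, which lies in $U_p=1$. So $\tau_B=\tau_{B'}$ on $Q_1$. This also holds on $C_Q(h)$, and hence on $Q$. Thus $u$ itself agrees with $t$ at $y$. This proves that $t\in\overline G$.

Finally, $t^p$ is trivial except on the sets $L_j$ with $j\in J_p$ not coarse, where it adds $\sum_ac_j(a)$ to the second coordinate. Let $e$ act as $t^p$ on those $L_j(C)$ for which $C\subseteq\mathcal B\times\{0\}$, and trivially elsewhere. On $D(x,y)$, the permutation $e$ agrees with $t^p$ if $x\in\mathcal B\times\{0\}$, and with the identity otherwise. So $e\in\overline G$. Now $te^{-1}$ has order $p$ and centralises $R$, and $\langle te^{-1}\rangle\times R$ is the required subgroup.
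\end{proof}

\begin{proof}[Proof of Theorem~$\ref{solvable}$]
A Hall $\pi$-subgroup of $G$ is transitive. Apply Proposition~\ref{marked} to it with $J=\emptyset$.
\end{proof}

\subsection{Non-solvable groups}

\begin{proof}[Proof of Theorem~$\ref{reduction}$]
Let $W\le\Sym(\Omega)$ be transitive and $2$-closed, of admissible degree $n$. Among the transitive subgroups of $W$, choose $G$ so that the orbits of its solvable radical $R$ are as large as possible. We assume that $R$ is intransitive and seek a contradiction.

\smallskip\noindent{\sc Step 1:} a perfect subnormal subgroup. Let $X$ be the set of $R$-orbits. By Lemma~\ref{normaliser}, the stabiliser in $G$ of an $R$-orbit induces a solvable group on it. So the kernel of $G$ on $X$ is $R$. Let $L/R=T_1\times\cdots\times T_k$ be a minimal normal subgroup of $G/R$, where the $T_i$ are isomorphic non-abelian simple groups. The orbits of $L$ on $\Omega$ are larger than those of $R$.

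Exactly one $T_i$ acts non-trivially on each $L$-orbit $\Delta\subseteq X$. Indeed, suppose that $T_1$ and $T_2$ both do. If $T_2$ fixes the $T_1$-orbits in $\Delta$, then it is semiregular on them, since it centralises $T_1$; this gives $4\mid n$. Otherwise, the size of a $T_1$-orbit in $\Delta$ and the size of a $T_2$-orbit on the set of $T_1$-orbits have product dividing $n$, contrary to Lemma~\ref{coprime}.

Let $E_i$ be the last term of the derived series of the preimage of $T_i$ in $G$. Being perfect, $E_i$ acts trivially on every $R$-orbit fixed by $T_i$. So the supports $\Sigma_i$ of the groups $E_i$ partition $\Omega$ and are permuted by $G$. Write
$$E:=E_1,\qquad\Sigma:=\Sigma_1,\qquad G_1:=N_G(E),\qquad A:=E\cap R,\qquad T:=E/A.$$
Then $G_1$ contains $R$ and is transitive on $\Sigma$. The simple group $T$ acts faithfully on the set $Y$ of $A$-orbits in $\Sigma$. Its point stabilisers are $\Aut(T)$-conjugates of one proper subgroup $H$ with $|T:H|$ dividing $n$, so Lemma~\ref{types} applies. Since $[R,E]\le A$, the group $R$ centralises $T$ on $Y$.

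\smallskip\noindent{\sc Step 2:} what we need. We shall find groups $\hat T\le\Sym(Y)$, $S\le\hat T$ and $\hat E\le W$ with the following properties.
\begin{description}
\item[(i)] $T\le\hat T\le T^{(2)}$, and $G_1$ normalises $\hat T$.
\item[(ii)] $S$ is solvable and has the same orbits as $T$, and every $G_1$-conjugate of $S$ is $\hat T$-conjugate to $S$.
\item[(iii)] $\hat E$ contains $E$, has support $\Sigma$, is normalised by $G_1$, and induces $\hat T$ on $Y$ with a solvable kernel $B$.
\end{description}

Suppose that this has been done. Let $\hat S$ be the preimage of $S$ in $\hat E$. Then $\hat S$ is solvable, and $\hat S$, $\hat E$ and $E$ have the same orbits. For each $i$, let $\hat E_i,\hat S_i,B_i$ be the conjugates of $\hat E,\hat S,B$ by an element of $G$ taking $\Sigma$ to $\Sigma_i$. Put $\hat G:=G\prod_i\hat E_i\le W$.

A permutation centralising $T$ also centralises $T^{(2)}$, because its graph is a $T$-invariant relation. Hence $[R,\hat E_i]\le B_i$, and so $R\prod_iB_i\unlhd\hat G$. By {\bf (ii)} and the Frattini argument, $G^*:=N_{\hat G}(\prod_i\hat S_i)$ supplements $\prod_i\hat E_i$ in $\hat G$. It also contains $\prod_i\hat S_i$, so it is transitive. Now $R\prod_i\hat S_i$ is a solvable normal subgroup of $G^*$ with the same orbits as $L$. This contradicts the choice of $G$.

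In case {\bf (I)} of Lemma~\ref{types}, we take $\hat T=T$, $\hat E=E$ and $S$ as in that lemma; the class of $S$ is $\Aut(T)$-invariant, so {\bf (ii)} holds. From now on, assume that {\bf (II)} or {\bf (III)} holds.

\smallskip\noindent{\sc Step 3:} cells. In case {\bf (III)}, let $M$ be the stabiliser of a projective point containing $H$. Let $N$ be the kernel mentioned in {\bf (II)}(c) in that case, and let $N:=H$ in all other cases. Then $1\ne N\unlhd M$, $N\le H$, and $H$ is transitive on the cosets of $M$ other than $M$. So a subgroup containing $H$ and not contained in $M$ is transitive on the cosets of $M$. It then contains every conjugate of $N$, and equals $T$. Thus $M$ is the only maximal subgroup containing $H$.

For $\alpha\in\Sigma$, let $M(\alpha)$ be the unique maximal subgroup of $T$ containing the stabiliser of $\alpha^A\in Y$. Call the fibres of the map $\alpha\mapsto M(\alpha)$ {\bf cells}. They are unions of $A$-orbits, so we also view them as subsets of $Y$, and they are permuted by $G_1$. We claim:
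\begin{description}
\item[($**$)] If $\alpha$ and $\beta$ lie in different cells, then $A$ is transitive on $\alpha^A\times\beta^A$.
\end{description}

Take a series $A=A_0>\cdots>A_s=1$ of normal subgroups of $G_1$ with elementary abelian factors. We show by induction on $i$ that $A$ is transitive on the pairs consisting of an $A_i$-orbit in $\alpha^A$ and an $A_i$-orbit in $\beta^A$. Assume this for $i$. Every $A_i$-orbit in $\Sigma$ consists of the same number $r$ of $A_{i+1}$-orbits. As $r$ is a prime power dividing $n$, we may assume that it is prime. The groups $U_\alpha:=(A_i)_\alpha A_{i+1}$ and $U_\beta:=(A_i)_\beta A_{i+1}$ are normal of index $r$ in $A_i$. If they differ, then $A_i$ is transitive on the pairs of $A_{i+1}$-orbits in $\alpha^{A_i}\times\beta^{A_i}$, and the inductive step follows.

Suppose that $U_\alpha=U_\beta=:U$. Then $N_E(U)$ contains $A_i$, $E_\alpha$ and $E_\beta$. The inductive hypothesis gives $A=A_\beta A_iA_\alpha$, so $A\le N_E(U)$. The images of $E_\alpha$ and $E_\beta$ generate $T$, because $M(\alpha)\ne M(\beta)$. Hence $U\unlhd E$. As $E$ is perfect, $Z:=A_i/U$ is central in $E/U$. The subgroup $E_\alpha A_i/U=(E_\alpha U/U)\times Z$ has index $|\alpha^E|/|\alpha^{A_i}|$ in $E/U$, and this is prime to $r$ since $|\alpha^E|$ is square-free. The transfer of its projection onto $Z$ is therefore a non-trivial homomorphism $E/U\to Z$. This contradicts the perfectness of $E$, and ($**$) is proved.

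\smallskip\noindent{\sc Step 4:} construction of $\hat E$. Suppose that $\hat T$ satisfies {\bf (i)} and
\begin{description}
\item[(iv)] each element of $\hat T$ agrees on each cell with some element of $T$.
\end{description}
Let $\hat E$ consist of the permutations of $\Omega$ that fix $\Omega\setminus\Sigma$ pointwise, agree on each cell with some element of $E$, and induce an element of $\hat T$ on $Y$. This is a group containing $E$ and normalised by $G_1$, and it maps onto $\hat T$ by {\bf (iv)}. Its kernel on $Y$ normalises the group induced by $A$ on each $A$-orbit, so it is solvable by Lemma~\ref{normaliser}.

Let $f\in\hat E$ and $\alpha,\beta\in\Omega$. If $\alpha$ and $\beta$ lie in different cells, then by {\bf (i)} some element of $E$ moves the pair $(\alpha^A,\beta^A)$ as $f$ does. By ($**$), we can adjust it by an element of $A$ so that it agrees with $f$ on $\alpha$ and $\beta$. For all other pairs, such an element of $E$ exists by the definition of $\hat E$. So $\hat E\le E^{(2)}\le W$, and {\bf (iii)} holds. It remains to find $\hat T$ and $S$ satisfying {\bf (i)}, {\bf (ii)} and {\bf (iv)}.

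\smallskip\noindent{\sc Step 5:} case {\bf (II)}. The groups $M(\alpha)$ are all conjugate in $T$. Otherwise the $T$-orbits on $Y$ would fall into two families interchanged by $G_1$, and $2|T:H|$ would divide $n$. So there are $m=|T:M|$ cells, and $T$ permutes them $2$-transitively. Let $\hat T$ be the group of all permutations of $Y$ that agree on each cell with some element of $T$. Then $\hat T=K\wr\Sym(m)$, where $K$ is the group induced by $M$ on its cell $\Phi$. Clearly $G_1$ normalises $\hat T$.

The stabilisers of the points of $\Phi$ are conjugates of $H$ under $N_{\Aut(T)}(M)$, and this group normalises $N$. So $N$ fixes $\Phi$ pointwise. Let $x\in T\setminus M$. We check that $N\cap M^x$ is transitive on each $M^x$-orbit in $\Phi^x$.

In (a) these orbits are single points. In (b) the assertion holds because $\M_{11}$ has subdegrees $1,1,20$ on the cosets of $\Alt(6)$. In (c), we have $T=\PGL(3,q)$; let $M$ and $M^x$ fix $\langle e_1\rangle$ and $\langle e_2\rangle$. Then $N\cap M^x$ contains the maps
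$$e_1\mapsto ae_1,\qquad e_2\mapsto e_2,\qquad e_3\mapsto e_3+be_1.$$
These induce a Borel subgroup of $\PGL(2,q)$ on the lines through $\langle e_2\rangle$. A Borel subgroup is transitive on the cosets of any subgroup that is transitive on these lines, and the assertion follows.

Consequently, for $y,y'\in Y$ in different cells, the $T$-orbit of $(y,y')$ consists of all pairs in $y^T\times y'^T$ whose entries lie in different cells. Hence $\hat T\le T^{(2)}$.

If $K$ is solvable, put $K_0:=K$. Otherwise we are in (c) with $K=\PGL(2,q)$, and we let $K_0$ be a Borel subgroup. In both cases $K_0$ is solvable and self-normalising, has the same orbits as $K$, and lies in an $\Aut(K)$-invariant conjugacy class. Let $S:=K_0\wr\Z_m$, with $\Z_m$ regular on the cells. Then $S$ has the same orbits as $T$. For $g\in G_1$, we can conjugate $S^g$ by an element of $K^m$ so that it meets $K^m$ in $K_0^m$. It then lies in $K_0\wr\Sym(m)$, and is conjugate to $S$ because the regular cyclic subgroups of $\Sym(m)$ are conjugate. So {\bf (ii)} holds.

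\smallskip\noindent{\sc Step 6:} case {\bf (III)}. Let $V:=\F_q^d$. As an $\SL(d,q)$-set, each $T$-orbit on $Y$ is isomorphic to the set of $D$-orbits on $V\setminus\{0\}$ or on $V^*\setminus\{0\}$. These isomorphisms are unique up to scalars, so they define an action of $\GL(d,q)$ on $Y$ that does not depend on any choices. Let $\hat T$ be its image, and let $S$ be the image of a Singer cycle of order $q^d-1$. Then $S$ has the same orbits as $T$.

Since $d\ge3$, the pointwise stabiliser in $\GL(d,q)$ of any two elements of $V\cup V^*$ contains matrices of every determinant. This gives $\hat T\le T^{(2)}$. It also gives {\bf (iv)}, because a cell consists of points lying over a single $1$-space of $V$ or $V^*$.

Each $g\in G_1$ induces an automorphism of $T$, which comes from a semilinear map $V\to V$ or $V\to V^*$. By the uniqueness just noted, $g$ normalises $\hat T$ and acts on it as the corresponding automorphism of $\GL(d,q)$ does. Such automorphisms preserve the conjugacy class of Singer subgroups. So {\bf (i)} and {\bf (ii)} hold, and the proof is complete.
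\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Theorems~\ref{reduction} and~\ref{solvable} together give (3)$\Rightarrow$(2). Automorphism groups of graphs are $2$-closed, so (2)$\Rightarrow$(1). Finally, a square-free integer of one of the types {\bf (A)}--{\bf (E)} is not a Cayley number, by Lemmas~\ref{typeB},~\ref{typeC} and~\ref{typeD} and the remarks preceding them. As divisors of Cayley numbers are Cayley numbers, (1)$\Rightarrow$(3).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{count}$]
Only $O(x^{1/2})$ Cayley numbers up to $x$ fail to be square-free. The result now follows from Theorem~\ref{main} and Lemma~\ref{ntlemma}.
\end{proof}

\section{Comments}\label{sec:comments}

Erd\H os~\cite{Erdos} showed that there are about $e^{-\gamma}x/\log_3x$ integers $n\le x$ with $\gcd(n,\phi(n))=1$. So Cayley numbers are asymptotically twice as numerous as these integers, and the proof of Lemma~\ref{ntlemma} shows that the constant is determined by type {\bf (A)} alone. Their rarity contrasts with the recent theorem of Su and Xia~\cite{SuXia} that the proportion of Cayley graphs among the vertex-transitive graphs of order $n$ tends to $1$.

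Our proofs do not use the explicit form of $\mathcal P$. That list is needed only to test a given integer, and it can be found in~\cite{LiS2005}. It rests on the classification of the primitive groups of square-free degree in~\cite{LiS2003}.

The main theorem of~\cite{DobsonS} is the case $n=1$ of the following statement.

\begin{cor}\label{cor}
Let $n$ be an odd square-free Cayley number. The prime divisors of $n$ lie in an infinite set $S$ of primes such that every vertex-transitive digraph whose order is a product of distinct elements of $S$ is a Cayley digraph.
\end{cor}

\begin{proof}
By Theorem~\ref{main} and iteration, it suffices to find an odd prime $p\nmid n$ with $np$ admissible. There are $\gg_nx/\log x$ primes $p\equiv2\pmod n$ with $2n<p\le x$. For these, $np$ has no divisor of type {\bf (A)} or {\bf (B)}, and $p$ is too large to play the role of $r$ in a divisor of type {\bf (C)} or {\bf (D)}. So, if $np$ is not admissible, then $dp\in\mathcal Z$ for some divisor $d$ of $n$. By Eq.~\eqref{eq:Z}, this happens for only $O_n(x^{1/2})$ of these primes.
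\end{proof}

Dobson and Spiga~\cite[Problem~4.2]{DobsonS} also asked for the square-free degrees at which every transitive $2$-closed group has a solvable transitive subgroup. Theorem~\ref{reduction} shows that all square-free Cayley numbers are such degrees. Its proof uses the absence of divisors of types {\bf (A)} and {\bf (B)} only through Lemma~\ref{types}, which suggests the following step towards a full answer.

\begin{prob}
Extend Lemma~$\ref{types}$ to the square-free integers with no divisor of type {\bf (C)}, {\bf (D)} or {\bf (E)}, and decide for which of them the conclusion of Theorem~$\ref{reduction}$ holds.
\end{prob}

\end{document}
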